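\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\HH{\mathcal H}
\newcommand\MM{\mathcal M}
\newcommand\FF{\mathfrak F}
\newcommand\ep{\varepsilon}
\newcommand\ev{\mathrm{ev}}
\newcommand\inn{\mathrm{in}}
\newcommand\out{\mathrm{out}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}{\Large\bf Local observables for a class of massless\\ multicomponent commutation relations}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small
\begin{center}{\bf Abstract}\end{center}

\noindent In two-dimensional Minkowski space, massless excitations are waves moving to the right or to the left, and their collisions are described by Buchholz's scattering operator. Models in which this operator is nontrivial have so far been constructed only with observables localized in unbounded wedges. We construct such models with strictly local observables. To a simply laced Dynkin diagram we attach a system of massless fermions, one for each vertex, in which neighbours move in opposite directions and scatter with the amplitude $(1+ipq)/(1-ipq)$. The diagram $A_2$ gives Zamolodchikov's goldstino model, which is expected to describe the flow from the tricritical to the critical Ising model. We prove that the vacuum is cyclic for the algebra of every double cone, that the theory is asymptotically complete, and that its scattering operator is the prescribed one. The proof doubles each particle by a sign label and builds local fields from a quasi-free functional on the doubled system. In particular, we prove that the resulting massless form factor series converges to a tempered two-point function.
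}\vspace{2mm}

\noindent{\bf Keywords:} Massless scattering; Local net; Quasi-free functional; Form factor; Dynkin diagram\vspace{2mm}

\noindent{\bf Mathematics Subject Classification (2020):} Primary 81T05, 81T40; Secondary 81R12, 81U40, 46L60.

\section{Introduction and preliminaries}

A collision theory for massless excitations of a local quantum field theory in two dimensions has existed since 1975. To our knowledge, no local theory has been constructed in which these excitations actually scatter.

In this paper we construct an infinite family of such theories and prove that they are asymptotically complete. The standard route to local observables in integrable models is closed in the massless case. We replace it by a construction based on explicit form factors.

\subsection{Collisions of massless waves}\label{sec:waves}

We use the light-ray coordinates $x=(x_R,x_L)$, where $x_R=x^0-x^1$ and $x_L=x^0+x^1$. A \emph{double cone} is a set
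\begin{equation}\label{eq:O}
O=(y_R,y_R')\times(y_L,y_L').
\end{equation}
A \emph{local net} assigns to each $O$ a von Neumann algebra $\mathcal A(O)$ on a Hilbert space $\mathcal K$. The algebras increase with $O$, commute for spacelike separated regions, and are covariant under a unitary representation of the proper orthochronous Poincar\'e group. The translations are $U(x)=e^{i(x_RP_R+x_LP_L)}$ with $P_R,P_L\ge0$. They have a unique invariant vector $\Omega$, which is cyclic for $\bigcup_O\mathcal A(O)$.

The spaces of right-moving and left-moving \emph{waves} are $\mathcal K_R:=\ker P_L$ and $\mathcal K_L:=\ker P_R$. Buchholz \cite{Bu} proved the following. For a local operator $B$, suitable time averages of $U(0,t)BU(0,t)^*$ converge strongly as $t\to+\infty$ and as $t\to-\infty$. Denote the limits by $B_R^\out$ and $B_R^\inn$, and define $B_L^\out$, $B_L^\inn$ in the same way from $U(t,0)$. Then, for $\mathrm{ex}\in\{\inn,\out\}$, the formula
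\[
\mathcal W^{\mathrm{ex}}\big(B_R^{\mathrm{ex}}\Omega\otimes D_L^{\mathrm{ex}}\Omega\big):=B_R^{\mathrm{ex}}D_L^{\mathrm{ex}}\Omega\qquad(B,D\text{ local})
\]
defines an isometry $\mathcal W^{\mathrm{ex}}:\mathcal K_R\otimes\mathcal K_L\to\mathcal K$. The net is \emph{asymptotically complete} if both isometries are onto. Its \emph{scattering operator} is $\mathcal W^\inn(\mathcal W^\out)^*$, and the net is \emph{interacting} if $\mathcal W^\inn\ne\mathcal W^\out$. The problem we solve is:
\begin{center}\emph{Is there an interacting, asymptotically complete local net of massless waves?}\end{center}

Conformal nets are never interacting \cite{T1}. Dybalski and Tanimoto \cite{DT} obtained the first interacting, asymptotically complete massless models, at the price of replacing double cones by wedges. Many further wedge-local models were found by Tanimoto \cite{T2} and by Bischoff and Tanimoto \cite{BT1,BT2}, see also \cite{LST}. These papers leave open whether any such model has enough observables in bounded regions. For the related models on one light ray studied in \cite{BLM}, local observables were found for constant scattering functions.

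For massive models, local observables are obtained from the modular nuclearity condition of Buchholz and Lechner \cite{BL}. It was verified for classes of scalar and diagonal S-matrices, and double cones above a minimal size, in \cite{Le,AL}. In the massless models below this condition is false (Remark~\ref{rem:nuc}).

The best known physical candidate is the goldstino model of Zamolodchikov \cite{Za}. Form factors for it were computed by Delfino, Mussardo and Simonetti \cite{DMS}, see also \cite{HDT}, and the first terms of the resulting series were studied numerically. We know of no proof of convergence for a form factor series with nontrivial scattering between right- and left-movers. For the massive sinh-Gordon model, convergence of two-point functions is a theorem of Kozlowski \cite{Ko}.

\subsection{Doubling of commutation relations}

Araki and Wyss \cite{AW} realized quasi-free states of fermions in the Fock space over two copies of the one-particle space. Lytvynov \cite{Ly} extended this construction to anyons, and Lytvynov and Othman \cite{LO} to multicomponent commutation relations. The main point is how the exchange function $Q$ is extended to the doubled space. In the scalar case, it is $Q$ between points of the same copy and $\overline Q$ between points of different copies. The second copy thus carries the antiparticles, and a particle fused with its antiparticle is invisible to all other particles \cite[Section~6.2]{LO}. A physical field is a sum of two operators, one from each copy, and its correlation functions are sums over pairings.

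In the same spirit, we double the half-line of momenta to the whole line, so that creation and annihilation operators satisfy one exchange relation. Our form factors also bear a resemblance to this construction: we write each particle as a sum of two auxiliary particles with labels $\ep=\pm1$. We pair only opposite labels, and we distribute the exchange function among the labels so that a particle--antiparticle pair is invisible. Locality of the resulting field then reduces to an identity for a single pairing.

\subsection{A short account of the results}

We fix a simply laced Dynkin diagram with at least two vertices and colour its vertices alternately as right- and left-moving. Each vertex carries a massless Majorana fermion. Two particles of neighbouring types, with momentum variables $p$ and $q$, scatter with the amplitude
\begin{equation}\label{eq:phi}
\varphi(pq),\qquad \varphi(z):=\frac{1+iz}{1-iz}.
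\end{equation}
These data define wedge algebras, and by intersection they define algebras $\mathcal A(O)$. Our main result, Theorem~\ref{thm:main}, states that $\Omega$ is cyclic for $\mathcal A(O)$ for \emph{every} double cone $O$. It also states that the net is asymptotically complete, with the scattering operator built from \eqref{eq:phi}. So the answer to the above question is yes.

The local operators are obtained from explicit form factors. The analytic core is Theorem~\ref{thm:conv}, which shows that their two-point series converges and is tempered. Each form factor is a sum of Boltzmann weights of a Coulomb gas, and this gas is stable because the adjacency matrix of a Dynkin diagram has norm less than $2$. However, the individual weights are not square-integrable at small momenta. We recover the necessary cancellation from the maximum principle for a polynomial.

Several ingredients have precedents. The wedge algebras are of the kind constructed in \cite{T2,BT1,BT2}. The function $f$ below is, up to normalization, the minimal form factor of \cite{DMS}. The same amplitude occurs in the massive homogeneous sine-Gordon models, see \cite{CFK}. Sums over signs appear in the sinh-Gordon and breather form factors of \cite{Lu,BK}. That residue equations imply weak locality goes back to Smirnov \cite{Sm}. Closed operators affiliated with local algebras were built from form factors in the massive Ising model in \cite{BC}. Coulomb gas estimates for form factors were used in \cite{Ko}.

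The text is arranged as follows. Section~\ref{sec:wedge} defines the net. In Section~\ref{sec:ff}, we define the form factors and prove weak locality. Section~\ref{sec:conv} proves convergence. Section~\ref{sec:main} contains the main theorem, and Section~\ref{sec:ex} discusses examples and the limits of the result.

\section{The wedge algebras}\label{sec:wedge}

Let $I$ be the vertex set of a Dynkin diagram of type $A$, $D$ or $E$, with $|I|\ge2$. Write $I=I_R\sqcup I_L$ so that each edge joins $I_R$ to $I_L$. The adjacency matrix has norm $2\kappa$ with $0<\kappa<1$. We fix numbers $m_a>0$ ($a\in I$). For a point $x$, we put $x_a:=m_ax_R$ if $a\in I_R$ and $x_a:=m_ax_L$ if $a\in I_L$.

A \emph{configuration} is a finite family $p=(p_j)_{j\in N}$ of nonzero real numbers, where $N=\bigsqcup_{a\in I}N_a$ and each $N_a$ is linearly ordered. We call $a_j:=a$ the type of $j\in N_a$, and put $\mathbf n:=(|N_a|)_{a\in I}$, $\mathbf n!:=\prod_a|N_a|!$ and $n:=|N|$. We write $j\sim l$ if $a_j$ and $a_l$ are joined by an edge. Products and sums over $j\sim l$ run over unordered pairs.

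Let $\HH=\HH_R\otimes\HH_L$ be the ordinary tensor product, over $a\in I$, of copies of the antisymmetric Fock space over $L^2(\R_+,dp)$. All vacuum vectors are denoted by $\Omega$, and scalar products are antilinear in the first argument. A vector of $\HH$ is a family of wave functions on positive configurations. We define unitary operators
\[
(U(x)\Phi)(p):=e^{i\sum_jx_{a_j}p_j}\,\Phi(p),\qquad (S\Phi)(p):=\prod_{j\sim l}\varphi(p_jp_l)\,\Phi(p).
\]
The boosts act by the unitary dilations $p_j\mapsto e^{\pm t}p_j$, with opposite signs on $I_R$ and $I_L$. The operator $S$ commutes with translations and boosts. It is the identity on $\HH_R\otimes\Omega$ and on $\Omega\otimes\HH_L$.

Let $c_a^*(p)$, $c_a(p)$ be the creation and annihilation operators in the factor $a$, and let $\Gamma_a:=(-1)^{|N_a|}$ be its parity operator. Operators in different factors commute. We double the half-line by setting
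\[
\psi_a(p):=c_a^*(p)\quad(p>0),\qquad \psi_a(p):=c_a(-p)\quad(p<0).
\]
For $u\in L^2(\R)$, the operator $\psi_a(u):=\int u(p)\psi_a(p)\,dp$ is bounded and depends norm-continuously on $u$. We have $\{\psi_a(u),\psi_a(v)\}=\int u(-p)v(p)\,dp$. Put $\psi_a^\inn(u):=S\psi_a(u)S^*$. Since $\varphi(-z)=\varphi(z)^{-1}$, for both signs of $p$ we get
\begin{equation}\label{eq:in}
\psi_a^\inn(p)=\psi_a(p)T_a(p),\qquad T_a(p):=\prod_{l:\ a_l\text{ adjacent to }a}\varphi(pp_l).
\end{equation}
Hence $\psi^\inn_a(p)\psi_b(q)=\varphi(pq)\psi_b(q)\psi_a^\inn(p)$ for adjacent $a,b$ and all real $p,q\neq0$. This is the doubled exchange function of \cite{Ly,LO}.

For $t\in\R$, let $H^\pm(t)$ be the space of functions $u(p)=\int g(s)e^{isp}\,ds$, where $g\in L^2(\R)$ is supported in $\{\pm(s-t)\ge0\}$. Thus $e^{-itp}H^\pm(t)$ is the Hardy space of the upper, respectively lower, half-plane.

\begin{lemma}\label{lem:comm}
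Let $a,b$ both lie in $I_R$ or both lie in $I_L$, and let $u\in H^-(t)$, $v\in H^+(t)$. Then $\psi_a(u)$ and $\psi_b^\inn(v)$ commute if $a\ne b$ and anticommute if $a=b$.
\end{lemma}

\begin{proof}
The operator $T_b(p)$ acts only on particles moving in the opposite direction. This settles the case $a\neq b$. For $a=b$, the anticommutator is multiplication by $\int u(-p)v(p)T_a(p)\,dp$. The function $T_a$ is bounded and analytic in the upper half-plane. So the integrand lies in the Hardy space $H^1$, and the integral is zero.
\end{proof}

Let $\HH^\ev=\HH_R^\ev\otimes\HH_L^\ev$ be the subspace on which all $\Gamma_a$ equal $1$. Let $\mathcal B_R^\pm$ be the von Neumann algebra on $\HH^\ev_R$ generated by the products $\psi_a(u)\psi_a(u')$ with $a\in I_R$ and $u,u'\in H^\pm(0)$. Define $\mathcal B_L^\pm$ in the same way. These are the half-line algebras of tensor powers of the chiral Ising net. We use their standard properties \cite{GF}: $\Omega$ is cyclic for each of them, $(\mathcal B_R^+)'=\mathcal B_R^-$, $(\mathcal B_L^+)'=\mathcal B_L^-$, and the modular groups are the dilations. In particular, the modular group of $\mathcal B_R^-\otimes\mathcal B_L^+$ consists of boosts. On $\HH^\ev$ we define
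\[
\MM:=(\mathcal B_R^-\otimes1)\vee S(1\otimes\mathcal B_L^+)S^*,\qquad
\MM^\circ:=S(\mathcal B_R^+\otimes1)S^*\vee(1\otimes\mathcal B_L^-).
\]
The next statement is of a known type \cite{T2,BT1}. We include its short proof.

\begin{proposition}\label{prop:dual}
The vector $\Omega$ is cyclic and separating for $\MM$, and $\MM'=\MM^\circ$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:comm}, $\MM^\circ\subset\MM'$. For $B\in\mathcal B_R^-$ and $D\in\mathcal B_L^+$, the operator $X=(B\otimes1)S(1\otimes D)S^*\in\MM$ satisfies
\[
X\Omega=B\Omega\otimes D\Omega,\qquad X^*\Omega=S(B^*\Omega\otimes D^*\Omega).
\]
The same formulas hold for $X=(1\otimes D)S(B\otimes1)S^*\in\MM^\circ$ with $B\in\mathcal B_R^+$, $D\in\mathcal B_L^-$. So $\Omega$ is cyclic and separating for both algebras.

Let $\mathsf T$ be the Tomita operator of $\mathcal B_R^-\otimes\mathcal B_L^+$. The formulas give $S\mathsf T\subset\mathsf T_\MM$ and
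\[
S\mathsf T^*\subset\mathsf T_{\MM^\circ}\subset\mathsf T_{\MM'}=\mathsf T_\MM^*\subset\mathsf T^*S^*.
\]
The two ends have the same domain, because $S$ commutes with the boosts. Hence $\MM^\circ$ is invariant under the modular group of $\MM'$. Since $\Omega$ is cyclic for $\MM^\circ$, Takesaki's theorem \cite{Ta} gives $\MM^\circ=\MM'$.
\end{proof}

Put $\MM(x):=U(x)\MM U(x)^*$. The algebra $\MM$ is boost invariant, and $\MM(x)\subset\MM$ whenever $x_R\le0\le x_L$. Following Borchers \cite{Bo}, for $O$ as in \eqref{eq:O} we set
\begin{equation}\label{eq:A}
\mathcal A(O):=\MM(y_R',y_L)\cap\MM(y_R,y_L')'.
\end{equation}
These algebras are increasing, local and Poincar\'e covariant by construction. What has to be proved is that they are large.

It is convenient to work on all of $\HH$. Let $\FF(O)$ be the commutant of the operators
\begin{equation}\label{eq:gen}
\Gamma_a\psi_a(u),\quad\Gamma_a\psi_a^\inn(v)\qquad\big(a\in I,\ u\in H^-(y_a),\ v\in H^+(y_a')\big).
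\end{equation}
This set is closed under adjoints. So $\FF(O)$ is a von Neumann algebra. It increases with $O$, is translation covariant, and is invariant under conjugation by each $\Gamma_a$. Call an operator \emph{even} if it commutes with all $\Gamma_a$. Products of two operators \eqref{eq:gen} give the generators of $\MM(y_R,y'_L)$ and of $\MM^\circ(y_R',y_L)$. Hence, by Proposition~\ref{prop:dual},
\begin{equation}\label{eq:even}
B\in\FF(O)\text{ even}\quad\Longrightarrow\quad B|_{\HH^\ev}\in\mathcal A(O).
\end{equation}

\section{Quasi-free form factors on the doubled system}\label{sec:ff}

From now on, $C$ and $K$ denote constants which depend only on the diagram and may change from line to line. We first factorize $\varphi$. For $z\in\mathbb C\setminus[0,\infty)$, let
\[
\log f(z):=\frac1\pi\int_0^\infty\frac{z\arctan t}{t(t-z)}\,dt.
\]

\begin{lemma}\label{lem:f}
(i) We have $f(\bar z)=\overline{f(z)}$ and
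\begin{equation}\label{eq:ff}
f(z)f(-z)=\frac1{1-iz}\qquad(\operatorname{Im}z>0).
\end{equation}
Consequently, $f(z+i0)=\varphi(z)f(z-i0)$ for $z>0$.

(ii) We have $|\log f(z)|\le C\log(2+|z|)$, and $|\log f(z)|\le C|z|^{1/2}$ if $|z|\le1$. The functions $f(z\pm i0)$ are smooth on $\R\setminus\{0\}$, and each derivative is bounded by a power of $|z|+|z|^{-1}$.

(iii) The function $\omega(\theta):=\log|f(e^\theta\pm i0)|+\frac14\log(1+e^{2\theta})$ satisfies
\[
\omega(\theta)=\frac14\int_0^\infty\frac{\tanh(\pi k/2)}{k\cosh(\pi k/2)}\cos k\theta\,dk.
\]
\end{lemma}

\begin{proof}
(i) The sum $\log f(z)+\log f(-z)$ equals the defining integral taken over all of $\R$. Write $2i\arctan t=\log(1+it)-\log(1-it)$. Close the contour in the lower half-plane for the first term and in the upper half-plane for the second. The result is $-\log(1-iz)$. The jump relation follows from \eqref{eq:ff} and its complex conjugate.

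(ii) If $\operatorname{Re}z\le0$, then $|t-z|\ge(t+|z|)/\sqrt2$. Therefore
\[
|\log f(z)|\le C\big(|z|\log(1+|z|^{-1})+\log(1+|z|)\big).
\]
Formula \eqref{eq:ff} and its conjugate transfer the stated bounds to $\operatorname{Re}z>0$. They also continue $f$, from either side of the cut, to the sector $|\arg z|<\pi/4$. Cauchy's estimates now bound the derivatives.

(iii) By \eqref{eq:ff}, $\omega(\theta)=\frac12\operatorname{Re}\big(\log f(e^\theta+i0)-\log f(-e^\theta)\big)$. Substituting $t=e^s$ and integrating by parts, we get
\[
\omega(\theta)=\frac1{2\pi}\,\mathrm{p.v.}\!\int_\R\frac{\arctan e^s}{\sinh(s-\theta)}\,ds=\frac1{4\pi}\int_\R\frac{\log\coth(|s-\theta|/2)}{\cosh s}\,ds.
\]
The Fourier transforms of $\log\coth(|s|/2)$ and $1/\cosh s$ are $\pi k^{-1}\tanh(\pi k/2)$ and $\pi/\cosh(\pi k/2)$, respectively.
\end{proof}

We fix a type $o\in I$, which will be the type of our field. Consider a configuration with $|N_o|$ odd and all other $|N_a|$ even. Append to $N_o$ a last element $\infty$. For labels $\ep\in\{\pm1\}^N$, put $\ep_\infty:=-1$. Given a function or distribution $g(p,p')$, define an antisymmetric matrix $G$ by
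\[
G_{jl}:=\begin{cases}g(p_j,p_l),&\ep_j=1,\ \ep_l=-1,\ l\ne\infty,\\ 1,&\ep_j=1,\ l=\infty,\\ 0,&\ep_j=\ep_l.\end{cases}
\]
Let $\Pf_\ep[g]$ be the product, over $a\in I$, of the Pfaffians of the blocks of $G$ indexed by $N_a$, with $\infty$ included for $a=o$. This is a quasi-free functional on the doubled system. Further, put
\begin{gather*}
M_\ep(p):=\prod_{j\sim l,\ \ep_j=\ep_l}(1-i\ep_jp_jp_l),\qquad Z[g]:=\sum_\ep M_\ep\Pf_\ep[g],\\
\Pi^\pm(p):=\prod_{j\sim l}f\big((p_j\pm i0)p_l\big).
\end{gather*}
Each factor of $\Pi^\pm$ is symmetric in $j$ and $l$, since the symbol $i0$ matters only when $p_j$ and $p_l$ have the same sign.

\begin{definition}
The \emph{form factors} of type $o$ are
\[
F^\pm:=\Pi^\pm Z[g^\pm],\qquad g^\pm(p,p'):=\frac1{2\pi i\,(p+p'\pm i0)}.
\]
On configurations with other parities, $F^\pm:=0$.
\end{definition}

Let $\mathcal S_0$ denote the Schwartz functions that vanish to infinite order on all hyperplanes $p_j=0$. Each term of a Pfaffian is a tensor product of distributions in disjoint sets of variables. By Lemma~\ref{lem:f}(ii), $\Pi^\pm M_\ep$ is a multiplier of $\mathcal S_0$. So $F^\pm$ is a well-defined distribution on $\mathcal S_0$. It is antisymmetric in the variables of each type.

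\begin{lemma}\label{lem:pair}
(i) Let $j,l$ be of the same type, with $\ep_j=1$, $\ep_l=-1$, $p_l=-p_j$ and $\pm p_j>0$. Then $\Pi^\pm M_\ep$ does not change when $j$ and $l$ are removed from the configuration.

(ii) Suppose that all types in a configuration lie in $I_R$, or all lie in $I_L$. Then $F^\pm=1$ if the configuration is one particle of type $o$, and $F^\pm=0$ otherwise.
\end{lemma}

\begin{proof}
(i) Let $s\sim j$ and $z:=p_jp_s$. For either value of $\ep_s$, the pair contributes together with $s$ exactly one factor to $M_\ep$, namely $1-iz$. Its contribution to $\Pi^\pm$ is $f((p_j\pm i0)p_s)f((-p_j\pm i0)p_s)$. Since $\pm p_j>0$, this is $f(z+i0)f(-z)$ if $z>0$ and $f(z)f(-z-i0)$ if $z<0$. By \eqref{eq:ff}, both equal $(1-iz)^{-1}$.

(ii) Here $\Pi^\pm=M_\ep=1$. Since $g^\pm$ is symmetric, $\sum_{\ep_j,\ep_l}G_{jl}=0$ for $j,l\ne\infty$, while $\sum_{\ep_j}G_{j\infty}=1$.
\end{proof}

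Let $\mathcal D\subset\HH$ be the space of finite-particle vectors whose wave functions, extended by zero, lie in $\mathcal S_0$. It is invariant under $S^{\pm1}$, $\Gamma_a$ and $\psi_a(u)$ with $u\in\mathcal S_0$. Put $H_0^\pm(t):=H^\pm(t)\cap\mathcal S_0$. This space is dense in $H^\pm(t)$. Indeed, one may multiply a Schwartz function from $H^\pm(t)$ by $\exp(-\delta(\mp ip)^{-1/2})$ and let $\delta\downarrow0$.

For a family $F$ of distributions on $\mathcal S_0$, antisymmetric in each type, the Wick series
\[
\mathbf W(F):=\sum_{\mathbf n}\frac1{\mathbf n!}\int F(p)\prod_{a\in I}\,{:}\!\prod_{j\in N_a}\psi_a(p_j){:}\ dp
\]
is a sesquilinear form on $\mathcal D$. Only finitely many terms contribute to each matrix element. We need two standard consequences of Wick's theorem.

First, for $u\in\mathcal S_0$,
\begin{equation}\label{eq:W1}
\psi_a(u)\mathbf W(F)-\Gamma_a\mathbf W(F)\Gamma_a\psi_a(u)=\mathbf W\Big(\int u(-p)F(p,\cdot)\,dp\Big),
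\end{equation}
where $p$ is the first variable of type $a$.

Second, consider a configuration in which the variables of each type are listed as $p_1,\dots,p_r>0>p_{r+1},\dots,p_{r+s}$. Take the matrix element of $\mathbf W(F)$ in which this type contributes $c^*(p_1)\dotsm c^*(p_r)\Omega$ on the left and $c^*(-p_{r+s})\dotsm c^*(-p_{r+1})\Omega$ on the right. It equals
\begin{equation}\label{eq:W2}
(\mathsf KF)(p):=\sum_{J\subset N}\sgn(J)\,F(p_{N\setminus J})\prod_a\Pf\big[\sgn(p_j)\,\delta(p_j+p_l)\big]_{j,l\in J\cap N_a}.
\end{equation}
Here each $|J\cap N_a|$ is even, and $\sgn(J)$ is the product of the signs of the permutations that move $J\cap N_a$ to the front of $N_a$.

For $h\in C_c^\infty(\R^2)$, we put $\hat h(p):=\int h(x)e^{i\sum_jx_{a_j}p_j}\,dx$ and define the form
\[
\Psi_o(h):=\mathbf W(\hat hF^+).
\]

\begin{proposition}\label{prop:loc}
(i) We have $\Psi_o(h)=S\,\mathbf W(\hat hF^-)\,S^*$.

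(ii) Let $\operatorname{supp}h\subset O$. As a form on $\mathcal D$, $\Psi_o(h)$ commutes with the operators \eqref{eq:gen} for $u\in H_0^-(y_a)$ and $v\in H_0^+(y_a')$.
\end{proposition}

\begin{proof}
(i) Put $d^\pm(p,p'):=\pm1_{\{\pm p>0\}}\,\delta(p+p')$. We claim that
\begin{equation}\label{eq:KF}
\mathsf KF^\pm=\Pi^\pm Z[g^\pm+d^\pm].
\end{equation}
Expand each Pfaffian on the right according to the set $J$ of indices paired by $d^\pm$. By the formula for the Pfaffian of a sum, this produces the sign $\sgn(J)$. By Lemma~\ref{lem:pair}(i), the pairs in $J$ may be removed from $\Pi^\pm M_\ep$ one after another. The sum over the labels outside $J$ then gives $F^\pm(p_{N\setminus J})$.

Consider a pair $\{j,l\}$ in $J$ with $p_j>0>p_l$. Exactly one choice of its labels contributes: $\ep_j=1$ for $d^+$, and $\ep_l=1$ for $d^-$. In both cases, the $(j,l)$ entry is $\delta(p_j+p_l)$. Comparison with \eqref{eq:W2} proves \eqref{eq:KF}.

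Now $g^+-g^-=-\delta(p+p')$ and $d^+-d^-=\delta(p+p')$. Therefore
\[
g^++d^+=g^-+d^-,
\]
and \eqref{eq:KF} gives $\mathsf KF^+=(\Pi^+/\Pi^-)\,\mathsf KF^-$. By Lemma~\ref{lem:f}(i),
\[
\frac{\Pi^+}{\Pi^-}=\prod_{j\sim l,\ p_j,p_l>0}\varphi(p_jp_l)\prod_{j\sim l,\ p_j,p_l<0}\varphi(p_jp_l)^{-1}.
\]
This is the factor by which conjugation with $S$ multiplies a matrix element. Finally, $\hat h$ does not change when a pair $p_j=-p_l$ of the same type is removed, so $\mathsf K(\hat hF^\pm)=\hat h\,\mathsf KF^\pm$.

(ii) Let $u\in H_0^-(y_a)$. In $g^+$, replace $i0$ by $i\eta$ with $\eta>0$. Fix all variables of $F^+$ except the first variable $p$ of type $a$. Then $F^+$ is analytic in $p$ in the upper half-plane, continuous up to the real line, and polynomially bounded.

Since $x_a>y_a$ on $\operatorname{supp}h$, the function $u(-p)\hat h(p,\cdot)$ is also analytic there, and it decreases faster than any power. By Cauchy's theorem,
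\[
\int u(-p)(\hat hF^+)(p,\cdot)\,dp=0.
\]
Let $\eta\downarrow0$. By \eqref{eq:W1}, $\Psi_o(h)$ commutes with $\Gamma_a\psi_a(u)$.

The same argument in the lower half-plane shows that $\mathbf W(\hat hF^-)$ commutes with $\Gamma_a\psi_a(v)$ for $v\in H_0^+(y'_a)$. Conjugate with $S$ and use (i).
\end{proof}

\section{Convergence of the form factor series}\label{sec:conv}

On positive configurations the symbol $i0$ in $g^\pm$ is irrelevant. There we write $F:=F^+=\Pi Z$, where $\Pi:=\Pi^+$ and $Z:=Z[g^+]$ is a rational function.

\begin{theorem}\label{thm:conv}
For all $E\ge2$,
\[
\sum_{\mathbf n}\frac1{\mathbf n!}\int_{(0,E)^n}|F(p)|^2\,dp\le CE^K.
\]
\end{theorem}

The proof rests on two lemmas. Note that $\Pf_\ep[g^+]=0$ unless
\begin{equation}\label{eq:charge}
\sum_{j\in N_a}\ep_j=\delta_{ao}\qquad\text{for all }a\in I.
\end{equation}
If \eqref{eq:charge} holds, each Pfaffian is, up to sign and powers of $2\pi i$, a Cauchy determinant. For $a=o$, the determinant is bordered by a column of ones. Hence, also for complex $p$,
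\begin{equation}\label{eq:cauchy}
|\Pf_\ep[g^+]|\le D_\ep(p):=\prod_a\ \prod_{j<l\text{ in }N_a}|\ep_jp_j-\ep_lp_l|^{\ep_j\ep_l}.
\end{equation}

\begin{lemma}\label{lem:gas}
Let $E\ge2$ and $0<p_j\le E$ for all $j$, and let $\ep$ satisfy \eqref{eq:charge}. Then
\[
|\Pi(p)M_\ep(p)|\,D_\ep(p)\le C^nE^K\prod_jp_j^{-1/2}.
\]
\end{lemma}

\begin{proof}
For $0\le\beta<\pi/2$, we use the classical integrals
\begin{align*}
V_\beta(\theta)&:=\tfrac12\log\big(4\cosh^2\theta-4\sin^2\beta\big)=V_\beta(0)+\int_0^\infty\frac{\cosh\beta k\,(1-\cos k\theta)}{k\sinh(\pi k/2)}\,dk,\\
W_\beta(\theta)&:=\tfrac12\log\frac{\cosh\theta+\sin\beta}{\cosh\theta-\sin\beta}=\int_0^\infty\frac{\sinh\beta k\,\cos k\theta}{k\cosh(\pi k/2)}\,dk.
\end{align*}
We take $\beta:=\kappa\pi/2$.

The rapidity of a particle is $\theta_j:=\log p_j$ for a type in $I_R$, and $\theta_j:=-\log p_j$ for a type in $I_L$. Let $\theta_*$ and $\theta_*'$ be the rapidities of particles of type $o$ with momenta $2E$ and $1/E$. Define vector-valued functions $\mu,\nu,\nu'$ by
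\[
\mu_a(k):=\sum_{j\in N_a}e^{ik\theta_j},\qquad \nu_a(k):=\sum_{j\in N_a}\ep_je^{ik\theta_j}-\delta_{ao}e^{ik\theta_*},
\]
and $\nu'$ like $\nu$, with $\theta_*'$ in place of $\theta_*$. By \eqref{eq:charge}, $\nu(0)=\nu'(0)=0$. We put
\[
\|\nu\|^2:=\int_0^\infty\frac{|\nu(k)|^2}{k\sinh(\pi k/2)}\,dk.
\]

\emph{Particles of the same type.} Add to $N_o$ a particle with label $-1$ and momentum $2E$. This multiplies $D_\ep$ by
\[
\prod_{j\in N_o}(2E+\ep_jp_j)^{-\ep_j}\ge2^{-n}(2E)^{-1}.
\]
Each type now has total label $0$, and therefore $\prod_{j<l}(p_jp_l)^{\ep_j\ep_l/2}=\prod_jp_j^{-1/2}$ within each type. For a pair with $\theta:=\theta_j-\theta_l$, we have
\[
\log\left(\frac{|\ep_jp_j-\ep_lp_l|}{\sqrt{p_jp_l}}\right)^{\ep_j\ep_l}=\frac{\ep_j\ep_l}2\log(2\cosh\theta-2\ep_j\ep_l)\le\frac12\big(\ep_j\ep_lV_\beta(\theta)-W_\beta(\theta)\big).
\]
The inequality comes from replacing $2\ep_j\ep_l$ by $2\ep_j\ep_l\sin\beta$.

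Sum over all pairs. Since $W_\beta\ge0$, we may drop the $W_\beta$-terms that involve the added particle. Including the diagonal terms $j=l$ costs at most $Cn$. Using $\cosh\beta k\ge1$, we obtain
\begin{equation}\label{eq:self}
\log\Big(D_\ep\prod_jp_j^{1/2}\Big)\le Cn+\log E-\frac14\|\nu\|^2-\frac14\int_0^\infty\frac{\sinh\beta k}{k\cosh(\pi k/2)}\,|\mu(k)|^2\,dk.
\end{equation}

\emph{Particles of neighbouring types.} For $j\sim l$ we have $\log(p_jp_l)=\pm(\theta_j-\theta_l)$. Hence
\[
\log|\Pi M_\ep|=\sum_{j\sim l}\omega(\theta_j-\theta_l)+\frac14\sum_{j\sim l}\ep_j\ep_l\log(1+p_j^2p_l^2).
\]
In the second sum, add a particle of type $o$ with label $-1$ and momentum $1/E$. This changes the sum by at most $n\log2$. We have
\[
\log(1+p_j^2p_l^2)=V_0(\theta_j-\theta_l)+\log p_j+\log p_l.
\]
The last two terms and the constant $V_0(0)$ drop out of the sum, because each type now has total label $0$.

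For every $z\in\mathbb C^I$, we have $\big|\sum_{\text{edges }\{a,b\}}\operatorname{Re}z_a\bar z_b\big|\le\kappa|z|^2$. Apply this to $\nu'(k)$ and $\mu(k)$. With Lemma~\ref{lem:f}(iii), we get
\begin{equation}\label{eq:mutual}
\log|\Pi M_\ep|\le Cn+\frac\kappa4\|\nu'\|^2+\frac\kappa4\int_0^\infty\frac{\tanh(\pi k/2)}{k\cosh(\pi k/2)}\,|\mu(k)|^2\,dk.
\end{equation}

Now add \eqref{eq:self} and \eqref{eq:mutual}. The terms with $\mu$ have a nonpositive sum, since $\kappa\tanh(\pi k/2)\le\beta k\le\sinh\beta k$. For the remaining terms,
\[
\kappa\|\nu'\|^2-\|\nu\|^2\le\frac\kappa{1-\kappa}\|\nu-\nu'\|^2=\frac{2\kappa}{1-\kappa}\log\cosh(\theta_*-\theta_*')\le\frac{2\kappa}{1-\kappa}\log(2E^2).\qedhere
\]
\end{proof}

The bound in Lemma~\ref{lem:gas} is not square-integrable at $p_j=0$. The next lemma uses the cancellation between different labels.

\begin{lemma}\label{lem:IR}
For $E\ge2$,
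\[
\int_{(0,E)^n}|F(p)|^2\,dp\le C^nE^K\big(n^{2/3}+\log E\big)^n.
\]
\end{lemma}

\begin{proof}
The rational function $Z$ is antisymmetric in the variables of each type. Its only poles are simple ones at $p_j+p_l=0$, with $j,l$ of the same type. Hence
\[
Z=\Delta P,\qquad \Delta(p):=\prod_a\ \prod_{j<l\text{ in }N_a}\frac{p_j-p_l}{p_j+p_l},
\]
where $P$ is a polynomial.

Put $L:=n^{2/3}+\log E$. Fix $p\in(0,E)^n$ with distinct coordinates, and let $J:=\{j:p_j<e^{-3L}\}$. For $j\notin J$, put $r_j:=p_j$. For $j\in J$, we choose a radius $r_j\in[e^{-2L},e^{-L}]$ as follows. Let
\[
\rho:=\prod\frac{r_j+r_l}{|r_j-r_l|},
\]
where the product is over all pairs of the same type that meet $J$. Take the numbers $\log r_j$ ($j\in J$) independent and uniformly distributed in $[-2L,-L]$. Since $\int_\R\log\coth(|s|/2)\,ds=\pi^2/2$, the expectation of $\log\rho$ is at most $\pi^2n|J|/(2L)$. So we may fix the radii so that
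\begin{equation}\label{eq:rho}
\rho^2\le e^{\pi^2n|J|/L}.
\end{equation}

By the maximum principle, there is a point $\zeta$ with $|P(p)|\le|P(\zeta)|$, where $|\zeta_j|=r_j$ for $j\in J$ and $\zeta_j=p_j$ for $j\notin J$. We have
\[
|r_j-r_l|\le|\zeta_j\pm\zeta_l|\le r_j+r_l,
\]
and each factor of $\Delta(p)$ has modulus at most $1$. It follows that
\[
|\Delta(p)|\le\rho\,|\Delta(\zeta)|,\qquad D_\ep(\zeta)\le\rho\,D_\ep(r).
\]

Next we compare $\Pi(p)M_\ep(\zeta)$ with $\Pi(r)M_\ep(r)$. The factors that do not involve $J$ coincide. Every other factor is $f(z)$ or $1\pm iz$ with $|z|\le e^{-L}E=e^{-n^{2/3}}$. There are at most $n^2$ of them in each product. By Lemma~\ref{lem:f}(ii), and since $n^2e^{-n^{2/3}/2}$ is bounded,
\[
|\Pi(p)M_\ep(\zeta)|\le C|\Pi(r)M_\ep(r)|.
\]

Combining these estimates with \eqref{eq:cauchy}, we get
\[
|F(p)|\le\rho\,|\Pi(p)Z(\zeta)|\le C\rho^2\sum_\ep|\Pi(r)M_\ep(r)|\,D_\ep(r),
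\]
where $\ep$ runs over the at most $2^n$ solutions of \eqref{eq:charge}. Apply Lemma~\ref{lem:gas} to $r$ and use \eqref{eq:rho}. This gives
\[
|F(p)|^2\le C^nE^K\prod_jw(p_j),\qquad w(p):=\begin{cases}1/p,&p\ge e^{-3L},\\ e^{2L+2\pi^2n/L},&p<e^{-3L}.\end{cases}
\]
Finally,
\[
\int_0^Ew(p)\,dp=e^{-L+2\pi^2n/L}+3L+\log E\le CL,
\]
because $-L+2\pi^2n/L\le-n^{2/3}+2\pi^2n^{1/3}\le\pi^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The sum of $1/\mathbf n!$ over all $\mathbf n$ with a given total $n$ is $|I|^n/n!$. By Lemma~\ref{lem:IR}, the series is at most
\[
E^K\sum_{n\ge1}\frac{C^n}{n!}\big(n^{2n/3}+(\log E)^n\big)\le E^K\Big(\sum_{n\ge1}\frac{C^nn^{2n/3}}{n!}+E^C\Big).
\]
The last sum is finite.
\end{proof}

\section{Local observables and scattering}\label{sec:main}

We first turn the forms $\Psi_o(h)$ into local operators.

\begin{theorem}\label{thm:field}
Let $o\in I$, let $O$ be a double cone, and let $h\in C_c^\infty(O)$. There is a closed, densely defined operator $X$ affiliated with $\FF(O)$ such that $\Omega$ lies in the domains of $X$ and $X^*$, and
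\[
\langle\Phi,X\Omega\rangle=\langle\Phi,\Psi_o(h)\Omega\rangle,\qquad\langle X^*\Omega,\Phi\rangle=\langle\Omega,\Psi_o(h)\Phi\rangle\qquad(\Phi\in\mathcal D).
\]
Moreover, $\Gamma_aX\Gamma_a=(-1)^{\delta_{ao}}X$ for all $a\in I$.
\end{theorem}

\begin{proof}
For a positive configuration $p$, we have $|F^+(-p)|=|F^+(p)|$. Indeed, $M_\ep(-p)=M_\ep(p)$, all Pfaffian terms have the same degree, and $\Pi^+(-p)=\overline{\Pi^+(p)}$. Furthermore, $\hat h(\pm p)$ decreases faster than any power of $\max_jp_j$, uniformly in $\mathbf n$. Split the integrals according to the dyadic size of $\max_jp_j$ and apply Theorem~\ref{thm:conv}. This gives
\[
\sum_{\mathbf n}\frac1{\mathbf n!}\int_{\R_+^n}|(\hat hF^+)(\pm p)|^2\,dp<\infty.
\]
Hence there are vectors $\xi,\xi^*\in\HH$ with $\langle\Phi,\Psi_o(h)\Omega\rangle=\langle\Phi,\xi\rangle$ and $\langle\Omega,\Psi_o(h)\Phi\rangle=\langle\xi^*,\Phi\rangle$ for $\Phi\in\mathcal D$.

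Let $\mathcal R$ be the unital $*$-algebra generated by the operators \eqref{eq:gen} with $u\in H_0^-(y_a)$ and $v\in H_0^+(y_a')$. It preserves $\mathcal D$, and $\mathcal R'=\FF(O)$. The restrictions to $\R_+$ of the functions in $H_0^-(y_a)$ are dense in $L^2(\R_+)$, since a nonzero Hardy function cannot vanish on a half-line. Induction on the particle number shows that the operators $\Gamma_a\psi_a(u)$ alone generate a dense subspace from $\Omega$. In particular, $\mathcal R\Omega$ is dense.

By Proposition~\ref{prop:loc}(ii), for $Y,Y'\in\mathcal R$,
\[
\langle Y'\Omega,Y\xi\rangle=\langle Y'\Omega,\Psi_o(h)Y\Omega\rangle=\langle Y'\xi^*,Y\Omega\rangle.
\]
So $Y\Omega\mapsto Y\xi$ is a well-defined operator, and its adjoint extends $Y'\Omega\mapsto Y'\xi^*$. It is therefore closable. Let $X$ be its closure.

The graph of $X$ is invariant under $Y\oplus Y$ for all $Y$ in the $*$-algebra $\mathcal R$. Hence it is invariant under $Y\oplus Y$ for all $Y\in\mathcal R''$. This means that $X$ is affiliated with $\FF(O)$. The last statement holds because $\Gamma_a\mathcal R\Gamma_a=\mathcal R$ and $\Gamma_a\xi=(-1)^{\delta_{ao}}\xi$.
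\end{proof}

For a bounded operator $B$ on $\HH$, let $B_R$ be its compression to $\HH_R\otimes\Omega\cong\HH_R$. Define $B_L$ in the same way.

\begin{lemma}\label{lem:asym}
Let $B\in\FF(O)$ commute with $\Gamma_b$ for all $b\in I_L$. Then, in the weak operator topology,
\[
U(0,t)BU(0,t)^*\longrightarrow\begin{cases}B_R\otimes1,&t\to+\infty,\\ S(B_R\otimes1)S^*,&t\to-\infty.\end{cases}
\]
The analogous statement holds with $R$ and $L$ interchanged.
\end{lemma}

\begin{proof}
The translated operator commutes with $\psi_b(u)$ for $b\in I_L$ and $u\in H^-(y_b+m_bt)$. The union of these spaces over $t$ is dense in $L^2(\R)$. So a weak limit point for $t\to+\infty$ commutes with all $\psi_b(u)$, $b\in I_L$. These operators act irreducibly on $\HH_L$, and hence the limit point has the form $D\otimes1$. Since $U(0,t)$ is the identity on $\HH_R\otimes\Omega$, we get $D=B_R$.

For $t\to-\infty$, apply the same argument to $S^*U(0,t)BU(0,t)^*S$, using the spaces $H^+(y_b'+m_bt)$. The compression is again $B_R$, because $S$ is the identity on $\HH_R\otimes\Omega$.
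\end{proof}

\begin{theorem}\label{thm:main}
For every simply laced Dynkin diagram with at least two vertices and all $m_a>0$, the algebras \eqref{eq:A} form a local net on $\HH^\ev$ with the following properties.

(i) The vector $\Omega$ is cyclic and separating for $\mathcal A(O)$, for every double cone $O$.

(ii) The net is asymptotically complete, with wave spaces $\HH_R^\ev$ and $\HH_L^\ev$.

(iii) Its scattering operator is the restriction of $S$ to $\HH^\ev$. In particular, the net is interacting.
\end{theorem}

\begin{proof}
(i) Fix a double cone $O$, and let $\mathfrak G:=\bigvee_x\FF(O+x)$. We first show that $\mathfrak G$ contains all bounded operators on $\HH$.

Let $o\in I_R$. Choose $h\in C_c^\infty(O)$ such that the entire function $u(p):=\int h(x)e^{ix_op}\,dx$ is not identically zero. Let $X$ be the operator from Theorem~\ref{thm:field}, and put
\[
B_n:=X\,1_{[0,n]}(|X|)\in\FF(O).
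\]
By the polar decomposition, $B_n\Omega\to X\Omega$ and $B_n^*\Omega\to X^*\Omega$. Each $B_n$ commutes with $\Gamma_b$ for $b\in I_L$. So, by Lemma~\ref{lem:asym}, $D_n:=(B_n)_R\otimes1$ belongs to $\mathfrak G$. By Lemma~\ref{lem:pair}(ii),
\[
D_n\Omega\to\psi_o(u)\Omega,\qquad D_n^*\Omega\to\psi_o(u)^*\Omega.
\]

Let $\mathcal R_1$ be the unital $*$-algebra generated by $\Gamma_a\psi_a(w)$ with $a\in I$ and $w\in H^-(y_a)$. As we saw above, $\mathcal R_1\Omega$ is dense. Each $D_n$ commutes with $\mathcal R_1$. For $a\in I_L$ this is obvious, and for $a\in I_R$ it follows by compression. The operator $\psi_o(u)$ also commutes with $\mathcal R_1$, because $u\in H^+(y_o)$. Hence $D_n\Phi\to\psi_o(u)\Phi$ and $D_n^*\Phi\to\psi_o(u)^*\Phi$ for all $\Phi\in\mathcal R_1\Omega$.

For $Y\in\mathfrak G'$ and $\Phi,\Phi'\in\mathcal R_1\Omega$, we therefore get
\[
\langle\Phi',Y\psi_o(u)\Phi\rangle=\lim_n\langle D_n^*\Phi',Y\Phi\rangle=\langle\psi_o(u)^*\Phi',Y\Phi\rangle.
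\]
Thus $\psi_o(u)\in\mathfrak G$. The algebra $\mathfrak G$ is translation invariant, and the functions $e^{isp}u(p)$, $s\in\R$, are total in $L^2(\R)$. So $\mathfrak G$ contains $\psi_o(v)$ for all $v\in L^2(\R)$. The same argument applies to $o\in I_L$. Since all these operators together act irreducibly, $\mathfrak G$ contains all bounded operators.

Now we use the Reeh--Schlieder argument. Let $O_1$ be a double cone containing the closure of $O$, and let $\Phi\perp\FF(O_1)\Omega$. For $B^{(1)},\dots,B^{(k)}\in\FF(O)$, the function
\[
\big\langle\Phi,U(x^{(1)})B^{(1)}U(x^{(2)})B^{(2)}\dotsm U(x^{(k)})B^{(k)}\Omega\big\rangle
\]
vanishes for small $x^{(1)},\dots,x^{(k)}$. By the spectrum condition, it is the boundary value of a function analytic in a tube. So it vanishes identically. Thus $\Phi\perp\mathfrak G\Omega$, and $\Phi=0$.

Every double cone can serve as $O_1$. Hence $\Omega$ is cyclic for each $\FF(O)$. Averaging over the finite group generated by the $\Gamma_a$ shows that the even part of $\FF(O)$ generates $\HH^\ev$ from $\Omega$. By \eqref{eq:even}, $\Omega$ is cyclic for $\mathcal A(O)$. By locality, it is also separating.

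(ii), (iii) On $\HH^\ev$, we have $\ker P_L=\HH_R^\ev\otimes\Omega$ and $\ker P_R=\Omega\otimes\HH_L^\ev$. Let $B,D\in\FF(O)$ be even. Time averages have the same weak limits as the operators in Lemma~\ref{lem:asym}. So, on $\HH^\ev$, the asymptotic operators of Subsection~\ref{sec:waves} are
\begin{gather*}
B_R^\out=B_R\otimes1,\qquad D_L^\out=1\otimes D_L,\\
B_R^\inn=S(B_R\otimes1)S^*,\qquad D_L^\inn=S(1\otimes D_L)S^*.
\end{gather*}
By the proof of (i), the vectors $B_R\Omega$ and $D_L\Omega$ are dense in $\HH_R^\ev$ and $\HH_L^\ev$, respectively. It follows that $\mathcal W^\out$ is the identity of $\HH_R^\ev\otimes\HH_L^\ev=\HH^\ev$ and that $\mathcal W^\inn=S|_{\HH^\ev}$. Both are unitary.

Finally, consider two particles of one type and two of a neighbouring type. On such states, $S$ multiplies by the nonconstant function $\prod_{j,l=1}^2\varphi(p_jq_l)$.
\end{proof}

\begin{remark}\label{rem:nuc}
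Modular nuclearity fails in these models. Let $\Delta_\MM$ be the modular operator of $\MM$, and let $x_R<0<x_L$. Take $B\in\mathcal B_R^-\otimes1$ with $0\ne B\Omega\perp\Omega$, and let $B_t$ be its dilations to large scales. The vectors $\Delta_\MM^{1/4}U(x)B_t\Omega$ tend weakly to zero, while their norms tend to $\|\Delta_\MM^{1/4}B\Omega\|>0$. So the map $B\mapsto\Delta_\MM^{1/4}U(x)B\Omega$ on $\MM$ is not even compact.
\end{remark}

\section{Examples}\label{sec:ex}

\subsection{The goldstino model}

For the diagram $A_2$, there is one right-moving and one left-moving Majorana fermion. The asymptotic waves are those of the critical Ising model. In terms of the rapidities $p=e^\theta$ and $q=e^{-\theta'}$,
\[
\varphi(pq)=-\tanh\Big(\frac{\theta-\theta'}2-\frac{i\pi}4\Big).
\]
This is the amplitude proposed by Zamolodchikov \cite{Za}. Its overall sign has no effect on $\HH^\ev$. For the right-moving field, the first two nonzero form factors are
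\[
F(p)=1,\qquad F(p;q_1,q_2)=-\frac p{2\pi}\,\frac{q_1-q_2}{q_1+q_2}\,f(pq_1+i0)\,f(pq_2+i0).
\]
Theorem~\ref{thm:main} shows that this S-matrix is realized by a local, asymptotically complete quantum field theory with no minimal length.

\subsection{Other diagrams}

Let $a$ and $b$ be neighbouring types, and let $k=m_ap$, $k'=m_bq$ be the light-ray momenta of two particles of these types. Their amplitude is
\[
\frac{m_am_b+ikk'}{m_am_b-ikk'}.
\]
A Dynkin diagram is a tree, so the products $m_am_b$ can be prescribed independently on all edges. Each diagram therefore gives a family of local theories with $|I|-1$ independent scales. For example, $D_4$ describes one left-moving fermion that scatters off three right-moving ones at three arbitrary scales.

\begin{remark}
The condition $\kappa<1$ enters only through Lemma~\ref{lem:gas}, and among connected graphs it singles out the Dynkin diagrams. We make no claim about graphs with $\kappa\ge1$, or about other functions in place of $\varphi$. We also do not prove the Wightman axioms for products of the fields $\Psi_o$. Finally, we do not prove the physical prediction that the short-distance limit of the $A_2$ model is the tricritical Ising model.
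\end{remark}

\begin{thebibliography}{99}\small

\bibitem{AL} S. Alazzawi, G. Lechner, Inverse scattering and local observable algebras in integrable quantum field theories, Comm. Math. Phys. 354 (2017), 913--956.

\bibitem{AW} H. Araki, W. Wyss, Representations of canonical anticommutation relations, Helv. Phys. Acta 37 (1964), 136--159.

\bibitem{BK} H. Babujian, M. Karowski, Sine-Gordon breather form factors and quantum field equations, J. Phys. A 35 (2002), 9081--9104.

\bibitem{BT1} M. Bischoff, Y. Tanimoto, Construction of wedge-local nets of observables through Longo--Witten endomorphisms. II, Comm. Math. Phys. 317 (2013), 667--695.

\bibitem{BT2} M. Bischoff, Y. Tanimoto, Integrable QFT and Longo--Witten endomorphisms, Ann. Henri Poincar\'e 16 (2015), 569--608.

\bibitem{Bo} H.-J. Borchers, The CPT-theorem in two-dimensional theories of local observables, Comm. Math. Phys. 143 (1992), 315--332.

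\bibitem{BC} H. Bostelmann, D. Cadamuro, Towards an explicit construction of local observables in integrable quantum field theories, Ann. Henri Poincar\'e 20 (2019), 3889--3926.

\bibitem{BLM} H. Bostelmann, G. Lechner, G. Morsella, Scaling limits of integrable quantum field theories, Rev. Math. Phys. 23 (2011), 1115--1156.

\bibitem{Bu} D. Buchholz, Collision theory for waves in two dimensions and a characterization of models with trivial S-matrix, Comm. Math. Phys. 45 (1975), 1--8.

\bibitem{BL} D. Buchholz, G. Lechner, Modular nuclearity and localization, Ann. Henri Poincar\'e 5 (2004), 1065--1080.

\bibitem{CFK} O. A. Castro-Alvaredo, A. Fring, C. Korff, Form factors of the homogeneous sine-Gordon models, Phys. Lett. B 484 (2000), 167--176.

\bibitem{DMS} G. Delfino, G. Mussardo, P. Simonetti, Correlation functions along a massless flow, Phys. Rev. D 51 (1995), 6620--6624.

\bibitem{DT} W. Dybalski, Y. Tanimoto, Asymptotic completeness in a class of massless relativistic quantum field theories, Comm. Math. Phys. 305 (2011), 427--440.

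\bibitem{GF} F. Gabbiani, J. Fr\"ohlich, Operator algebras and conformal field theory, Comm. Math. Phys. 155 (1993), 569--640.

\bibitem{HDT} D. X. Horv\'ath, P. E. Dorey, G. Tak\'acs, Roaming form factors for the tricritical to critical Ising flow, J. High Energy Phys. 07 (2016), 051.

\bibitem{Ko} K. K. Kozlowski, On convergence of form factor expansions in the infinite volume quantum Sinh-Gordon model in 1+1 dimensions, Invent. Math. 233 (2023), 725--827.

\bibitem{Le} G. Lechner, Construction of quantum field theories with factorizing S-matrices, Comm. Math. Phys. 277 (2008), 821--860.

\bibitem{LST} G. Lechner, J. Schlemmer, Y. Tanimoto, On the equivalence of two deformation schemes in quantum field theory, Lett. Math. Phys. 103 (2013), 421--437.

\bibitem{Lu} S. Lukyanov, Form factors of exponential fields in the sine-Gordon model, Modern Phys. Lett. A 12 (1997), 2543--2550.

\bibitem{Ly} E. Lytvynov, Gauge-invariant quasi-free states on the algebra of the anyon commutation relations, Comm. Math. Phys. 351 (2017), 653--687.

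\bibitem{LO} E. Lytvynov, N. Othman, Quasi-free states on a class of algebras of multicomponent commutation relations, arXiv preprint, March 2023.

\bibitem{Sm} F. A. Smirnov, Form Factors in Completely Integrable Models of Quantum Field Theory, World Scientific, 1992.

\bibitem{Ta} M. Takesaki, Conditional expectations in von Neumann algebras, J. Funct. Anal. 9 (1972), 306--321.

\bibitem{T1} Y. Tanimoto, Noninteraction of waves in two-dimensional conformal field theory, Comm. Math. Phys. 314 (2012), 419--441.

\bibitem{T2} Y. Tanimoto, Construction of wedge-local nets of observables through Longo--Witten endomorphisms, Comm. Math. Phys. 314 (2012), 443--469.

\bibitem{Za} Al. B. Zamolodchikov, From tricritical Ising to critical Ising by thermodynamic Bethe ansatz, Nuclear Phys. B 358 (1991), 524--546.

\end{thebibliography}

\end{document}
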